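# Higher differentials for central Frattini extensions, nilmanifolds and $HF^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adem and Pakianathan computed the mod $p$ cohomology of a class of central Frattini extensions for large $p$, and asked whether the Eilenberg–Moore spectral sequence of a central extension of elementary abelian groups can fail to collapse. We give a finite complex computing the cohomology of their groups at every prime, and determine exactly which differentials can be nonzero. At $p=2$ every Eilenberg–Moore differential occurs. The same construction gives two-step nilpotent groups with smaller mod $p$ cohomology than their Lie rings. It also disproves the Ozsváth–Szabó conjecture on $HF^\infty$ of three-manifolds, over $\mathbb Z$ and over every $\mathbb F_p$.

## 1. Introduction

Fix a prime $p$ and integral 2-forms $q_k=\sum_{i<j}q_{kij}e_ie_j$, $1\le k\le r$, in exterior variables $e_1,\dots,e_l$. Let $\Gamma_q=\mathbb Z^l\times\mathbb Z^r$ with product
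$$(v,z)(v',z')=\Big(v+v',\ z+z'+\big(\textstyle\sum_{i<j}q_{kij}v_iv'_j\big)_k\Big).$$
Let $G_q$ be the quotient obtained by reducing $v$ mod $p^2$ and $z$ mod $p$. We have central extensions
$$\mathbb Z^r\to\Gamma_q\to\mathbb Z^l,\qquad V=(\mathbb Z/p)^{l+r}\to G_q\to W=(\mathbb Z/p)^l .$$
The second has $k$-invariants $\beta e_i$ and $q_k$. We call it an *AP extension* if the $q_k$ are linearly independent mod $p$. It is then Frattini, and for odd $p$ these are the extensions of [AP, Theorem 1.1].

The $E_3$-page of the Lyndon–Hochschild–Serre (LHS) spectral sequence of $\Gamma_q$ is
$$\operatorname{Tor}_{\mathbb F_p[c_1,\dots,c_r]}(\Lambda(e_1,\dots,e_l),\mathbb F_p),\qquad c_k\mapsto q_k .$$
This is also the mod $p$ cohomology of the Lie ring $\mathfrak L_q$ with bracket $q$.

### Previous results

Adem and Pakianathan, using work of Lambe–Priddy and Cenkl–Porter, proved collapse at $E_3$ for $p>r+1$. They expected collapse at all primes for the universal extensions $U(n,p)$. The corresponding additive statement for free two-step nilpotent groups is due to Kuz'min and Semenov [KS]. Perturbed Koszul complexes computing $H^*(\Gamma_q)$ go back to Gugenheim–May [GM] and Huebschmann [Hu].

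Question 6.1 of [AP] asks whether the Eilenberg–Moore spectral sequence of $BG\to BW\to K(V,2)$ can fail to collapse at $E_2$, and, if so, for conditions ensuring collapse. For odd $p$ that sequence has differentials even when $W=0$, so the substantive question is collapse of the LHS sequence at $E_3$, the form used in [AP]. For $p=2$ the question stands as posed. Schochet [Sc] found non-collapse for a simply connected two-stage Postnikov system. I know of no earlier example for these group extensions.

There is a parallel problem for a closed oriented three-manifold $Y$ with a torsion spin$^c$ structure. Ozsváth and Szabó constructed a spectral sequence
$$\Lambda^*H^1(Y)[U^{\pm1}]\Rightarrow HF^\infty(Y).$$
They conjectured [OS, Conjecture 4.10] that its only differential is contraction with the triple cup product. The homology of that contraction is the *cup homology* $HC^\infty(Y)$. Kronheimer and Mrowka [KM] proved the monopole version over $\mathbb Q$. Lin and Miller Eismeier [LM] found an explicit integral complex and asked whether its homology is always cup homology. After extensive computation, this was conjectured in [FM, Conjecture 2].

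### New results

**Theorem A.** *Let $p$ be any prime.*

1. *Let $n\ge3$. Some AP extension has $d_n\neq0$ in its mod $p$ LHS spectral sequence if and only if $n\equiv2\pmod{p-1}$. The same holds for the groups $\Gamma_q$.*
2. *For every $n\ge2$, some central Frattini extension of elementary abelian 2-groups has $d_n\ne0$ in its mod 2 Eilenberg–Moore spectral sequence.*

**Theorem B.** *Let $p$ be any prime.*

1. *Additively, $H^*(G_q;\mathbb F_p)$ is a polynomial algebra on $l+r$ generators of degree 2, tensored with the cohomology of the explicit finite complex of Theorem 3.1.*
2. *The LHS sequences of $G_q$ and $\Gamma_q$ collapse at $E_3$ if $r\le2p-2$, or if $l\le 2p-1$, or if each $q_k$ is a monomial (as for $U(n,p)$).*
3. *Collapse fails for an AP extension with $r=2p+1$. Moreover, the group of block unitriangular integer matrices with block sizes $(2,2,2p-1)$ has strictly smaller total mod $p$ Betti number than its Lie ring.*

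Thus the hypothesis $p>r+1$ can be replaced by $2p\ge r+2$. Only the values $r=2p-1$ and $r=2p$ remain undecided.

Write $hf_p(Y)$ and $hc_p(Y)$ for the ranks over $\mathbb F_p[U^{\pm1}]$ of $HF^\infty(Y;\mathbb F_p)$ and $HC^\infty(Y;\mathbb F_p)$.

**Theorem C.**

1. *For every prime $p$ there is a $Y$ with $b_1(Y)=8p$ and $hf_p(Y)<hc_p(Y)$. Equality holds whenever $b_1(Y)\le2p$.*
2. *The Ozsváth–Szabó conjecture is false over $\mathbb Z$ and over every $\mathbb F_p$.*
3. *For every positive multiple $s$ of $p-1$, there is a $Y$ for which the mod $p$ spectral sequence of Kronheimer and Mrowka's twisted complex has $d_{2s+3}\ne0$.*

### Two conflicts with the literature

For odd $p$, the pro-$p$ completion of the matrix group in Theorem B(3) is saturable, has Lie algebra $\mathfrak L_q\otimes\mathbb Z_p$, and has the same mod $p$ cohomology as the discrete group. It therefore contradicts the main theorem and the first conjecture of the preprint [GGG]. The proof there passes from unipotence of class at most $p$ on a Lie algebra to the same property on its exterior powers, which is not valid.

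Theorem C(1) at $p=2$ contradicts [Li, Theorem 1.1], which asserts $hf_2=hc_2$. I have not located the faulty step there. Remark 4.4 gives a check by hand that needs only [LM, Theorem A] and the first correction term displayed in the introduction of [LM].

## 2. Sums over trees

Let $\Lambda$ be the exterior algebra over a commutative ring on a finite set of variables, with left derivatives $\partial_v$. Write a 3-form as a sum of monomial terms, $\omega=\sum_Em_E$. The three-element sets $E$ that occur are its *triples*.

A *tree* is a nonempty set $T$ of triples whose bipartite incidence graph with $\bigcup T$ is a tree. A *junction* is a variable lying in at least two triples of $T$. Choose a root $E_0\in T$, let $v(E)$ be the variable of $E$ nearest the root, and put
$$m_T=m_{E_0}\prod_{E\ne E_0}\partial_{v(E)}m_E .$$
This is independent of the root, since $m_E\,\partial_vm_{E'}=m_{E'}\,\partial_vm_E$ when $E\cap E'=\{v\}$.

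For a set $J$ of variables, a *$J$-tree* is a tree with all junctions in $J$. Define
$$\tau_J(\omega)=\sum_{J\text{-trees }T}t^{|T|-1}m_T\in\Lambda[t].$$
It has degree 3 if $\deg t=-2$, and it reduces to $\omega$ at $t=0$. Being odd, it squares to zero. Put
$$\mathcal H_J(\omega)=H(\Lambda_{\mathbb F_p}[t],\tau_J(\omega)),$$
where the differential is left multiplication. When $J$ contains all variables, $\tau_J$ is a form of the series of insertion powers in [LM].

**Lemma 2.1.** *Let $\omega=\omega_0+c\,xyz$, where $\{x,y,z\}$ is not a triple of $\omega_0$. Put $\hat v=v(1+t\,\partial_v\tau_J(\omega_0))$ for $v\in J$, and $\hat v=v$ otherwise. Then $\tau_J(\omega)=\tau_J(\omega_0)+c\,\hat x\hat y\hat z$.*

*Proof.* Root a tree containing the new triple at that triple. Deleting the root leaves at most one tree $T_v$ at each $v\in\{x,y,z\}\cap J$, and $m_T=c\,xyz\prod\partial_vm_{T_v}$. Conversely, a choice of trees $T_v$ either assembles to a tree or repeats a variable in this product, making it zero. ∎

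**Lemma 2.2.** *Let $\tau\in\Lambda_{\mathbb F_p}[t]$ have degree 3. Filter $(\Lambda,\tau|_{t=1})$ by exterior degree, and let $n_s$ be the rank of the differential of the spectral sequence that raises this degree by $2s+3$. Then*
$$H(\Lambda[t],\tau)\cong\mathbb F_p[t]^f\oplus\bigoplus_{s\ge1}\big(\mathbb F_p[t]/t^s\big)^{n_s},$$
*where $f=\dim H(\Lambda,\tau|_{t=1})$. Also $\dim H(\Lambda,\tau|_{t=0})=f+2\sum_{s\ge1} n_s$.*

*Proof.* By graded Smith normal form, the complex is a sum of copies of $\mathbb F_p[t]$ and of two-term complexes $t^s:\mathbb F_p[t]\to\mathbb F_p[t]$, $s\geq 0$, on homogeneous generators. Setting $t=1$ gives a filtered decomposition. Each assertion is clear on each summand. ∎

Write $\sigma_i$ for the $i$th elementary symmetric function.

**Lemma 2.3.** *Suppose $v\in J$ and every triple containing $v$ contains one of $n\le2p-2$ other variables $w_1,\dots,w_n$. Then $\mathcal H_J(\omega)\cong\mathcal H_{J\setminus v}(\omega)$.*

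*Proof.* First, $\sigma_i\in(\sigma_1)$ in $\mathbb F_p[u_1,\dots,u_n]/(u_j^2)$ for all $i\ge1$. For $i<p$, use $\sigma_i=\sigma_1^i/i!$. For $|I|=i\ge p$, choose $I'\subset I$ of size $c=n-i+1\le p-1$. Modulo $\sigma_1$,
$$c!\,u_I=u_{I\setminus I'}\Big(\sum_{j\in I'}u_j\Big)^c\equiv u_{I\setminus I'}\Big(-\sum_{j\notin I}u_j\Big)^c=0 .$$

Now assign each triple containing $v$ to a $w_j$ that it contains. This gives
$$\tau_{J\setminus v}=\tau_0+v(P_1+\dots+P_n),$$
where $\tau_0$ and the $P_j$ do not involve $v$, and $P_j$ is even and divisible by $w_j$. In particular $P_j^2=0$. Cutting $J$-trees at $v$ gives
$$\tau_J=\tau_0+v\sum_{i\ge1}t^{i-1}\sigma_i(P)=\tau_0+v(1+tF)\,\sigma_1(P),$$
with $F$ even, nilpotent and free of $v$. The automorphism $v\mapsto v(1+tF)$ carries $\tau_{J\setminus v}$ to $\tau_J$. ∎

## 3. The cohomology of $\Gamma_q$

Put $\omega_q=\sum_kq_ky_k$. Call the $y_k$ the *central* variables, and let $J=\{e_1,\dots,e_l\}$. Every integral 3-form in which each triple contains exactly one central variable arises this way.

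**Theorem 3.1.** *Over any commutative ring, $H^*(\Gamma_q)$ is the cohomology of $(\Lambda(e,y),\tau_J(\omega_q)|_{t=1})$, with $e_Iy_K$ in degree $|I|+r-|K|$. Filtering by $|I|$ gives the LHS spectral sequence from $E_2$ on.*

*Proof.* Use normalized inhomogeneous cochains, with $C^*(\mathbb Z^l)\subset C^*(\Gamma_q)$. Let $\chi_i(v,z)=v_i$ and $\xi_k(v,z)=-z_k$, so that $d\xi_k=q_k(\chi)$. Define
$$(D_if)(g_1,\dots,g_n)=\chi_i(g_1\cdots g_n)\,f(g_1,\dots,g_n).$$
This is a derivation of the cup product. The coboundary formula gives $dD_i-D_id=-[\chi_i,\,\cdot\,]$, where the bracket is the graded commutator.

Tensor with $\Lambda(y)$, giving $y_k$ degree $-1$. We construct $\theta\in C^*(\mathbb Z^l)\otimes\Lambda(y)$ of degree 1 and an invertible $g\in C^*(\Gamma_q)\otimes\Lambda(y)$ of degree 0 with
$$dg=g\theta .$$
Start with $\theta=0$ and $g=1$, and treat $k=1,\dots,r$ in turn.

Given the current pair, put $\hat\chi_i=\chi_i+D_i\theta$ and $h_i=(D_ig)g^{-1}$. Then
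$$dD_ig=(D_ig)\theta+g\hat\chi_i-\chi_ig,\qquad\text{so}\qquad g\hat\chi_ig^{-1}=\chi_i+dh_i .$$
Hence $g\,q_k(\hat\chi)\,g^{-1}=d\eta$, where
$$\eta=\xi_k+\sum_{i<j}q_{kij}(h_i\chi_j-\chi_ih_j+h_i\,dh_j).$$
Replace $(\theta,g)$ by
$$\big(\theta+q_k(\hat\chi)y_k,\ (1+\eta y_k)g\big).$$
Since $y_k^2=0$, the equation $dg=g\theta$ persists. It implies $d\theta+\theta^2=0$.

On $\mathbb Z^r$ all $\chi_i$ and $D_i$ vanish. So the final $g=\sum g_Ky_K$ restricts there to $(1+\xi_ry_r)\cdots(1+\xi_1y_1)$, and the $g_K$ restrict to cocycles forming a basis of $H^*(\mathbb Z^r)$.

Multiplying by $g$ and taking the coefficient of $y_1\cdots y_r$ defines a chain map
$$\big(C^*(\mathbb Z^l)\otimes\Lambda(y),\,d+\theta\big)\to C^*(\Gamma_q),\qquad fy_K\mapsto\pm g_{K^c}f .$$
Filter the source by the degree of $f$. Give the target the Hochschild–Serre filtration, whose $j$th term consists of cochains depending only on the cosets of their last $j$ arguments. Its $E_1$-page is $C^*(\mathbb Z^l;H^*(\mathbb Z^r))$, by restriction of the other arguments [HS, Ch. II]. Our map is filtered and is an isomorphism on $E_1$.

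Finally, let $b_i$ be the standard basis of $\mathbb Z^l$. The map
$$\alpha:C^*(\mathbb Z^l)\to\Lambda(e),\qquad\alpha(f)=\sum_{i_1,\dots,i_n} f(b_{i_1},\dots,b_{i_n})\,e_{i_1}\cdots e_{i_n},$$
is a quasi-isomorphism of dg algebras, and $\alpha D_i=e_i\partial_{e_i}\alpha$. Thus $\alpha\hat\chi_i=e_i(1+\partial_{e_i}\alpha\theta)$. Lemma 2.1 and induction on $k$ give $\alpha\theta=\tau_J(\omega_q)|_{t=1}$. The map $\alpha\otimes1$ is filtered and is an isomorphism on $E_2$. ∎

A differential raising the $e$-degree by $s+2$ raises the $y$-degree by $s+1$. Lemma 2.2 therefore gives:

**Corollary 3.2.** *For $s\ge1$, the rank of the mod $p$ LHS differential $d_{s+2}$ of $\Gamma_q$ is the multiplicity of $\mathbb F_p[t]/t^s$ in $\mathcal H_J(\omega_q)$.*

## 4. Constructing torsion

In this section we work over $\mathbb F_p$. Put $m=2p-1$, and regard
$$A=\mathbb F_p[u_1,\dots,u_m]/(u_j^2)$$
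as a subalgebra of $\Lambda(x_1,y_1,\dots,x_m,y_m)$ through $u_j=x_jy_j$. For an $A$-module $M$ put
$$\varphi=\sum_{i\ge1}t^{i-1}\sigma_i(u),\qquad C(M)=M[t]/\varphi M[t].$$
The operator $\varphi$ appears in Jabuka and Mark's computation for $\Sigma_g\times S^1$ [JM]. We first find modules for which $C(M)$ has torsion, and then realize them inside tree complexes.

**Lemma 4.1.**

(a) *$C(A/\sigma_1A)$ has nonzero $t$-torsion.*

(b) *For every $n\ge1$ there is a finite-dimensional graded $A$-module $M$, with $\deg u_j=1$, such that $\mathbb F_p[t]/t^{n(p-1)}$ is a direct summand of $C(M)$.*

*Proof.* Let $A_0$ be the span of $\sigma_0,\dots,\sigma_m$. It is a subalgebra, since $\sigma_i\sigma_k=\binom{i+k}{i}\sigma_{i+k}$. By Lucas's theorem all $\binom mi$, $0\le i\le m$, are units. The map $u_I\mapsto\sigma_{|I|}/\binom m{|I|}$ is an $A_0$-linear retraction $A\to A_0$, because
$$\binom mi\binom{m-i}k=\binom m{i+k}\binom{i+k}i .$$

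(a) Since $\sigma_1\sigma_{p-1}=0$, the retraction shows that $\sigma_p\notin\sigma_1A$. So on $(A/\sigma_1A)[t]$ the operator $\varphi$ is nonzero and divisible by $t$.

(b) Let $Z$ have basis $z_i,z_i'$ for $1\le i\le n$, in degrees $(i-1)(p-1)$ and $i(p-1)+1$ respectively. Put
$$\sigma_pz_i=z_i',\qquad\sigma_1z_{i+1}=z_i',$$
and let all other products of a basis vector with a $\sigma_k$, $k\ge1$, vanish. This is an $A_0$-module, since $\sigma_1$ and $\sigma_p$ are indecomposable in $A_0$.

The relations in $C(Z)$ are $t^{p-1}z_1'=0$ and $z_i'+t^{p-1}z_{i+1}'=0$. So $z_n'$ generates a summand $\mathbb F_p[t]/t^{n(p-1)}$. Take $M=A\otimes_{A_0}Z$, which has $Z$ as an $A_0$-summand. ∎

### From presentations to 3-forms

Take disjoint sets of variables $\{a\},X,S,R$, with all $x_j,y_j$ in $X$. For $\rho\in R$ let $\ell_\rho$ be a linear combination of products $xs$ with $x\in X$ and $s\in S$. Let $N$ be the $\Lambda(X)$-module with generators $S$ and relations $\ell_\rho$. Put
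$$\omega'=\sum_\rho\rho\,\ell_\rho,\qquad\omega=a\sigma_1+\omega' .$$

**Lemma 4.2.**

(a) *$C(N)$ is a direct summand of $H(\Lambda[t],a\varphi+\omega')$.*

(b) *If $a\in J$ and $J\cap(R\cup S)=\emptyset$, then $C(N)$ is a direct summand of $\mathcal H_J(\omega)$.*

*Proof.* Define the *weight* of a monomial as the number of $S$-variables present plus the number of $R$-variables absent. Multiplication by $a\varphi+\omega'$ preserves weight. We show that $C(N)$ is a summand of the weight-one part.

(a) Let $\Lambda'_1$ be the span of the weight-one monomials without $a$, and let $\Pi$ be the product of all $R$-variables. Then $\Lambda'_1$ is free over $\Lambda(X)$ on the elements $\partial_\rho\Pi$ and $s\Pi$. We have
$$\omega'\cdot\partial_\rho\Pi=\ell_\rho\Pi,\qquad \omega'\cdot s\Pi=0 .$$
Thus $H'=H(\Lambda_1',\omega')$ has $N$ as an $A$-module summand.

The subcomplex $a\Lambda_1'[t]$ gives an exact sequence for the weight-one homology $H$:
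$$0\to C(H')\to H\to\ker(\varphi|_{H'[t]})\to0 .$$
The last module is free over $\mathbb F_p[t]$, so the sequence splits.

(b) No variable of $R\cup S$ is a junction. So a $J$-tree with $k$ triples from $\omega'$ contains exactly $k$ variables from each of $R$ and $S$. Hence $\tau_J$ preserves weight, and trees with $k\ge2$ act as zero in weight one.

The trees with $k=0$ sum to $a\varphi$. By Lemma 2.1, those with $k=1$ sum to $\psi(\omega')$. Here $\psi$ is the algebra map sending $x\in X\cap J$ to $x(1+t\,\partial_x(a\varphi))$ and fixing the other variables. It is the identity modulo $a$ and on multiples of $a$. So it is a weight-preserving automorphism fixing $a\varphi$, and it identifies the weight-one complex with that of part (a). ∎

### A small example

**Proposition 4.3.** *Consider the form in $8p$ variables*
$$\omega=\sum_{j=1}^{m}\big(a\,x_jy_j+b\,y_jz_j+c\,z_jw_j+d\,w_jx_j\big).\tag{$*$}$$
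*If $a\in J$, then $\dim H(\Lambda,\tau_J|_{t=1})<\dim H(\Lambda,\omega)$.*

*Proof.* Each of $x_j,y_j,z_j,w_j$ lies in two triples. By Lemma 2.3 we may assume $J\subset\{a,b,c,d\}$. Every $J$-tree is then a single triple or a star about one of these four variables.

Grade $\Lambda$ by giving $a,x_j,y_j$ degree 0, giving $z_j,w_j$ degree 1, giving $b,d$ degree $-1$, and giving $c$ degree $-2$. Every triple has degree 0. Stars about $b$, $c$ or $d$ with at least two triples have positive degree. Writing $\omega'=\omega-a\sigma_1$, the associated filtration gives
$$\dim H(\Lambda,\tau_J|_{t=1})\le\dim H(\Lambda,(a\varphi+\omega')|_{t=1}).$$

Apply Lemma 4.2(a) with $X=\{x_j,y_j,c\}$, $S=\{b,w_j\}$ and $R=\{z_j,d\}$. The relations of $N$ are
$$y_jb+cw_j=0,\qquad\sum_j x_jw_j=0 .$$
They imply $\sigma_1b=0$, so $1\mapsto b$ defines a map $A/\sigma_1A\to N$. The assignments $b\mapsto c$ and $w_j\mapsto y_j$ define a map $N\to\Lambda(X)/(\sigma_1)$. The composite is an isomorphism onto the $A$-summand $(A/\sigma_1A)c$.

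So $A/\sigma_1A$ is a summand of $N$, and $C(N)$ has torsion by Lemma 4.1(a). Lemma 2.2, applied to $a\varphi+\omega'$, gives the strict inequality. ∎

**Remark 4.4 (a check by hand for $p=2$).** Write $[f,g,h]$ for the sum of $f_1g_2h_3$ over the distinct rearrangements of $(f,g,h)$, and put $n_j=x_jy_jw_j$. Modulo 2, the form $(*)$ annihilates both
$$\eta=(ac+bd)[z,z,z]+ad[x,z,z],\qquad\eta'=c[w,w,n]+b[y,w,n].$$
Let $\tau_5$ be the sum of the monomials $E\cup E'$ over unordered pairs of triples meeting in exactly one variable. Mod 2, this is the second insertion power of [LM]. The product $\eta\tau_5\eta'$ is the top class, the only contribution being
$$bd[z,z,z]\cdot a\sigma_2\cdot c[w,w,n].$$
So $\tau_5\eta$ is not a multiple of $\omega$, and the first higher differential is nonzero.

### Realizing every module

**Proposition 4.5.** *Let $M$ be a finite-dimensional graded $A$-module. There are integral 2-forms $q_k$, independent mod $p$, such that $C(M)$ is a direct summand of $\mathcal H_J(\omega_q)$. This holds both when $J$ is the set of noncentral variables and when $J$ is the set of all variables.*

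*Proof.* We encode $M$ by a layered presentation, in the spirit of Valiant's encoding of formulas by determinants [Va]. After shifting and adding trivial summands, assume $M=\bigoplus_{i=0}^nM_i$ with every $M_i\ne0$. Choose a homogeneous basis.

Let $X$ consist of the $x_j,y_j$ and new variables $v_i,w_i,w_i',w_i''$ for $0\le i\le n$. For each basis vector $\mu\in M_i$ and each $1\le j\le m$, take generators $s_\mu,s'_{\mu j},s''_{\mu j}$ and relation variables $\rho_{\mu j},\rho'_{\mu j},\rho''_{\mu j}$. The respective relations are
$$v_is_\mu-w_is'_{\mu j},\qquad y_js'_{\mu j}-w_i's''_{\mu j},\qquad x_js''_{\mu j}-w_i''s_{u_j\mu}.$$
Here $\mu\mapsto s_\mu$ is extended linearly. Lift the coefficients to $\mathbb Z$ and form $\omega=a\sigma_1+\omega'$.

*The form defines a group.* Declare $y_j,w_i',\rho_{\mu j},\rho''_{\mu j}$ central. Each triple contains exactly one central variable. The corresponding 2-forms contain, respectively, the monomials $ax_j$, $\rho'_{\mu j}s''_{\mu j}$, $w_is'_{\mu j}$ and $x_js''_{\mu j}$. Each such monomial occurs in only one of the 2-forms, so these are independent mod $p$.

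*$C(N)$ is a summand of $\mathcal H_J$.* Each variable of $R\cup S$ occurs together with at most two variables of $X$. For $s_\mu$ these are $v_i$ and $w''_{i-1}$, and the other cases are visible in the relations. Since $2\le2p-2$, Lemma 2.3 removes $R\cup S$ from $J$. Lemma 4.2(b) now applies.

*$M$ is an $A$-summand of $N$.* Put $\Theta_i=-w_iw_i'w_i''$. The three relations give
$$u_jv_is_\mu=\Theta_is_{u_j\mu}\quad\text{in }N .$$
Choose signs inductively in
$$L_i=\pm\Theta_0\cdots\Theta_{i-1}v_{i+1}\cdots v_n,\qquad K_i=\pm v_0\cdots v_{i-1}\Theta_{i+1}\cdots\Theta_n$$
so that $L_{i+1}v_{i+1}=L_i\Theta_i$ and $\Theta_{i+1}K_{i+1}=-v_iK_i$. Then $\iota(\mu)=L_iv_is_\mu$ defines an $A$-linear map $M\to N$.

Define a $\Lambda(X)$-linear map $\pi:N\to\Lambda(X)\otimes_AM$ by
$$s_\mu\mapsto\Theta_iK_i\otimes\mu,\qquad s'_{\mu j}\mapsto v_iw_i'w_i''K_i\otimes\mu,\qquad s''_{\mu j}\mapsto y_jv_iw_i''K_i\otimes\mu .$$
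Substitution shows that all three relations are respected.

We have $\pi\iota(\mu)=\pm\Omega\otimes\mu$, where $\Omega$ is the product of all $v_i,w_i,w_i',w_i''$. The submodule $A\Omega\cong A$ is a summand of $\Lambda(X)$, with complement spanned by the remaining monomials. Hence $\iota$ is split injective, and $C(M)$ is a summand of $C(N)$. ∎

## 5. Passing to finite groups

In this section "degree" means total degree. For a module $E$ over a connected graded algebra $Q$, write $\bar E=E/Q_+E$. Part (a) below is the argument of Duflot and Broto–Henn [BH].

**Lemma 5.1.**

(a) *Let $Q\to E$ and $\Delta:E\to H\otimes E$ be maps of connected graded algebras, with $(\epsilon\otimes1)\Delta=1$. If $H$ is free over $Q$ through $(1\otimes\epsilon)\Delta$, then $E$ is free over $Q$.*

(b) *Suppose $Q^1=0$. Let $E$ be a bounded-below dg $Q$-module such that $E$ and $H(E)$ are free graded modules. Then $\overline{H(E)}\to H(\bar E)$ is an isomorphism.*

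*Proof.* (a) Filter $H\otimes E$ by degree in $E$. The quotients $H\otimes E^n$ are free over $Q$, so $H\otimes E$ is free. Its retract $E$ is projective and bounded below, hence free.

(b) Choose a $Q$-linear quasi-isomorphism $H(E)\to E$, and let $C$ be its cone. Suppose $H(\bar C)$ is nonzero, with lowest degree $n$. The complex $Q_+C$ is filtered with quotients $Q^i\otimes\bar C$ for $i\ge2$, so it has no cohomology in degrees at most $n+1$. Then $H^n(C)=H^n(\bar C)\ne0$, a contradiction. ∎

**Proposition 5.2.**

(a) *For $s\ge3$, the LHS pages satisfy $E_s(G_q)\cong\mathbb F_p[\zeta_1,\dots,\zeta_{l+r}]\otimes E_s(\Gamma_q)$, with $\deg\zeta_i=2$.*

(b) *For $p=2$ and $s\ge2$, the Eilenberg–Moore differential $d_s$ of $G_q$ is nonzero exactly when the LHS differential $d_{s+1}$ of $\Gamma_q$ is nonzero.*

*Proof.* (a) Let the $\zeta_i$ be the Bocksteins of a basis of $H^1(V)$, and put $Q=\mathbb F_p[\zeta]$. The $\zeta_i$ transgress to the Bocksteins of the $k$-invariants. These lie in the ideal $(\beta e_1,\dots,\beta e_l)$, which is killed by $d_2$. So the $\zeta_i$ are permanent cycles.

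The complex $(E_2(G_q),d_2)$ is $Q$ tensored with the Koszul complex of $(\beta e_i,q_k)$ over $H^*(W)$. The $\beta e_i$ form a regular sequence with quotient $\Lambda(e)$. Therefore $\Gamma_q\to G_q$ induces an isomorphism $\overline{E_3(G_q)}\cong E_3(\Gamma_q)$.

Multiplication $V\times G_q\to G_q$ induces $\Delta:E_s(G_q)\to H^*(V)\otimes E_s(G_q)$. By Lemma 5.1(a), every page is free over $Q$. By Lemma 5.1(b) and induction, $\overline{E_s(G_q)}\cong E_s(\Gamma_q)$ for all $s\ge3$.

(b) Write $\mathcal E_s$ for the Eilenberg–Moore pages, taken over $K=K(\mathbb Z^r,2)$ in the case of $\Gamma_q$. By Serre's theorem, $H^*K(V,2)$ is polynomial on the fundamental classes $\iota_{\nu,0}$ and the classes
$$\iota_{\nu,n}=Sq^{2^{n-1}}\cdots Sq^2Sq^1\iota_{\nu,0},\qquad n\ge1 .$$
Number them so that $\iota_{i,0}\mapsto e_i^2$ for $i\le l$.

For $n\ge1$, the image of $\iota_{\nu,n}$ in $\mathbb F_2[e]$ has the form $\sum f_ie_i^2$, since positive Steenrod operations vanish on a torus. In the Koszul complex, with exterior generators $[\iota_{\nu,n}]$, the elements
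$$[\iota_{\nu,n}]+\sum_i f_i[\iota_{i,0}]$$
are therefore cycles. They have degree $2^n\ge2$, and they are permanent because they lie in $\operatorname{Tor}_1$.

Let $Q$ now be the exterior algebra on these cycles. As in (a), $\mathcal E_2(G_q)=Q\otimes\mathcal E_2(\Gamma_q)$, and the natural map to $\mathcal E_2(\Gamma_q)$ is reduction modulo $Q_+$.

Addition on $K(V,2)$ induces $\Delta:\mathcal E_s(G_q)\to H\otimes\mathcal E_s(G_q)$. Here $H$, the exterior algebra on all the $[\iota_{\nu,n}]$, is the collapsed spectral sequence of the path fibration. It is free over $Q$. Lemma 5.1 again gives $\mathcal E_s(G_q)\cong Q\otimes\mathcal E_s(\Gamma_q)$ for all $s\ge2$. By counting dimensions, $d_s$ vanishes for $G_q$ exactly when it vanishes for $\Gamma_q$.

It remains to compare the two spectral sequences of $\Gamma_q$. Take a $C^*(K)$-resolution $C^*(K)\otimes\Lambda(\xi_1,\dots,\xi_r)$ of the cochains on the path space, perturbing the Koszul resolution [GM]. Base change gives a $C^*(\mathbb Z^l)$-linear map
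$$C^*(\mathbb Z^l)\otimes\Lambda(\xi)\to C^*(B\Gamma_q)$$
that identifies $\Lambda(\xi)$ with the cohomology of the fibre. Filtering by $\xi$-degree gives the Eilenberg–Moore sequence, and filtering by base degree gives the LHS sequence.

Base change along $\alpha$ preserves both $E_2$-pages. On $\Lambda(e)\otimes\Lambda(\xi)$ the two degrees add up to the total degree. So the filtrations agree up to reindexing, and the Eilenberg–Moore $d_s$ corresponds to the LHS $d_{s+1}$. ∎

**Proof of Theorem A.** Let $s$ be a positive multiple of $p-1$. Lemma 4.1(b), Proposition 4.5 and Corollary 3.2 give forms $q_k$, independent mod $p$, with $d_{s+2}\ne0$ for $\Gamma_q$.

Conversely, let $\lambda$ be a primitive root mod $p$. The endomorphism $(v,z)\mapsto(\lambda v,\lambda^2z)$ acts on $E_n^{i,j}(\Gamma_q)$ by $\lambda^{i+2j}$. So $d_n\ne0$ forces $\lambda^{n-2}\equiv1\pmod p$.

Proposition 5.2 transfers both statements to $G_q$ and gives part (2). ∎

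**Proof of Theorem B.** Part (1) follows from Theorem 3.1 and Proposition 5.2(a).

For (2), if $r\le2p-2$ or $l\le2p-1$, Lemma 2.3 removes every variable from $J$, and $\tau_\emptyset=\omega_q$. If each $q_k$ is a monomial, root each tree at its triple with least $k$. This gives $\tau_J=\sum q_ky_k(1+tf_k)$, with each $f_k$ even and without constant term. That is the image of $\omega_q$ under the automorphism $y_k\mapsto y_k(1+tf_k)$. In each case $\mathcal H_J$ is torsion-free, so Corollary 3.2 and Proposition 5.2(a) give collapse.

For (3), apply Proposition 4.3. Taking $y_j,c,d$ central in $(*)$ gives $2p+1$ independent 2-forms. Taking $y_j,w_j$ central instead gives the forms $ax_j-bz_j$ and $cz_j-dx_j$. These are the entries of the product of a generic $2\times2$ matrix and a generic $2\times m$ matrix, so they define the stated block unitriangular group. ∎

## 6. Three-manifolds

Let $\omega\in\Lambda^3_{\mathbb Z}(e_1,\dots,e_b)$ be the triple cup product of $Y$, where $b=b_1(Y)$. We use the following published results.

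* Every integral 3-form is the triple cup product of some $Y$ [Su].
* $HF^\infty$ is isomorphic to the monopole group $\overline{HM}_*$ [KLT].
* For a torsion spin$^c$ structure, $\overline{HM}^*$ is the cohomology of $(C^*(\mathbb T)[t^{\pm1}],d+t\xi)$. Here $\mathbb T$ is a triangulated $b$-torus, and $\xi$ is a cocycle of class $\omega$ pulled back by a simplicial map $\mathbb T\to SU(2)$. See [KM, §§34.3, 35.1] and the introduction of [LM].
* Call $\theta\in tC[[t]]$ a *twisting element* of a dg algebra $C$ if it has degree 1 and $d\theta+\theta^2=0$. Quasi-isomorphisms induce bijections on gauge classes of twisting elements, and they preserve twisted cohomology and its $t$-adic spectral sequence [LM, §1].

The spectral sequence in Theorem C(3) is this $t$-adic one, indexed so that $d_3$ is multiplication by $t\omega$.

The next proposition is a form of [LM, Theorem A]. We derive it so that our signs and conventions can be checked directly.

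**Proposition 6.1.** *Let $J$ contain all variables. Under the quasi-isomorphisms $C^*(\mathbb T)\leftarrow C^*(\mathbb Z^b)\xrightarrow{\alpha}\Lambda$, the element $t\xi$ corresponds to $t\,\tau_J(\omega)$.*

*Proof.* Gauge equivalence in $\Lambda$ is equality, so we may compute the corresponding element over $\mathbb Q$.

For a 3-cocycle $z$ on a simplicial set and an $n$-cochain $f$, put
$$(D_zf)(0,\dots,n+2)=\sum_{i=1}^nz(i-1,i,i+1,i+2)\,f(0,\dots,i-1,i+2,\dots,n+2).$$
This is the cup-one product with $z$, up to sign. It is a derivation, and $dD_z-D_zd=-[z,\,\cdot\,]$.

Following Kraines [Kr] and [LM], let $\theta=K(z)$ solve
$$\partial_t\theta=z+D_z\theta,\qquad\theta|_{t=0}=0 .$$
Then $F=d\theta+\theta^2$ satisfies $\partial_tF=D_zF$, so $F=0$. The construction is natural. Its gauge class depends only on $[z]$, because cohomologous cocycles extend to a cocycle on the cylinder.

On $SU(2)$ we have $D_zz=0$ for dimension reasons, so $K(\xi)=t\xi$. We must therefore compute $\kappa=\alpha(\theta)$ for $\theta=K(z)$ with $z=\omega(\chi)\in C^3(\mathbb Z^b)$.

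Let $b_I$ be the shuffle product of the bar cycles $[b_i]$, $i\in I$. For a bar chain $c$, put
$$\alpha_c(f)=\sum_If(c*b_I)\,e_I,$$
where $*$ is the shuffle product. Since the $b_I$ are cycles, $\alpha_c(df)=\alpha_{\partial c}(f)$. Splitting each shuffle at the cup product gives
$$\alpha_{[g|h]}(\theta^2)=\alpha_{[g|h]}(\theta)\,\alpha(\theta)+\alpha_{[g]}(\theta)\,\alpha_{[h]}(\theta)+\alpha(\theta)\,\alpha_{[g|h]}(\theta).$$
The outer terms cancel, since their factors are odd. So $d\theta+\theta^2=0$ shows that $\mu(g)=1+\alpha_{[g]}(\theta)$ satisfies
$$\mu(g+h)=\mu(g)\mu(h).$$

From the definitions, $e_i\mu(b_i)=e_i(1+\partial_{e_i}\kappa)$; call this element $\hat e_i$. For $z_0=\chi_i\chi_j\chi_k$ we get
$$\alpha(z_0+D_{z_0}\theta)=e_ie_je_k\,\mu(b_i+b_j+b_k)=\hat e_i\hat e_j\hat e_k .$$
Hence $\partial_t\kappa=\omega(\hat e)$ and $\kappa|_{t=0}=0$, which determines $\kappa$.

The series $t\tau_J=\sum t^{|T|}m_T$ satisfies the same equation. Its derivative is the sum over trees with a marked triple, and cutting at that triple as in Lemma 2.1 gives $\omega(\hat e)$. ∎

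**Proof of Theorem C.** Let $J$ contain all variables. By Proposition 6.1, duality and universal coefficients,
$$hf_p(Y)=\dim H(\Lambda_{\mathbb F_p},\tau_J|_{t=1}),\qquad hc_p(Y)=\dim H(\Lambda_{\mathbb F_p},\omega).$$

(1) Realize $(*)$ by a manifold $Y$ and apply Proposition 4.3. If $b\le2p$, every triple containing a given variable meets any fixed set of $b-2$ other variables. Lemma 2.3 then removes all of $J$, which gives equality.

(2) Over $\mathbb F_p$ this follows from (1). Over $\mathbb Z$ we must allow for extension problems.

Let $Y_n$ be the connected sum of $n$ copies of the manifold $Y$ realizing $(*)$. Both complexes for $Y_n$ are tensor powers of those for $Y$. So
$$hf_p(Y_n)=hf_p(Y)^n,\qquad hc_p(Y_n)=hc_p(Y)^n .$$
Let $H$ and $H'$ be the sums of two consecutive graded pieces of $HF^\infty(Y_n;\mathbb Z)$ and $HC^\infty(Y_n;\mathbb Z)$ respectively. If the conjecture held, $H$ would have a filtration with at most $8pn+1$ steps and associated graded group $H'$. Every subquotient $S$ of a finitely generated abelian group $H$ satisfies $\dim S/pS\le\dim H/pH$. By universal coefficients,
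$$hc_p(Y)^n\le2\dim H'/pH'\le2(8pn+1)\dim H/pH\le2(8pn+1)\,hf_p(Y)^n .$$
This is false for large $n$.

(3) Realize the form given by Lemma 4.1(b) and Proposition 4.5, and apply Lemma 2.2 and Proposition 6.1. ∎
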